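# Tours in Abelian Cayley Digraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** A connected Cayley digraph of a finite abelian group need not be Hamiltonian. Counterexamples of outdegree two go back to Rankin. Locke and Witte found circulant counterexamples of outdegree three and left open whether there are any of greater outdegree. We prove that the outdegree of a counterexample is bounded: there is an absolute constant $C$ such that every connected Cayley digraph of a finite abelian group with outdegree at least $C$ is Hamiltonian. We also show that outdegree four suffices whenever the four generators satisfy no short relation. The proofs adapt the method of pseudotours and switches which Beluhov used to construct leaper tours.

## 1 Introduction

Let $G$ be a finite abelian group and let $S\subseteq G\setminus\{0\}$ be a generating set. The *Cayley digraph* $\operatorname{Cay}(G,S)$ has vertex set $G$ and an arc $v\to v+s$ for all $v\in G$ and $s\in S$. Its outdegree is $|S|$. When $G$ is cyclic, we call it a *circulant digraph*. A *tour* is a directed Hamiltonian cycle.

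If we forget the directions of the arcs, a Hamiltonian cycle exists as soon as $|G|\ge3$ [3]. With directions this fails already for $\operatorname{Cay}(\mathbb Z_6,\{2,3\})$. It is natural to expect that such failures are caused by a shortage of generators.

*Question **A**.* Is there a constant $C$ such that every connected circulant digraph of outdegree at least $C$ has a tour?

*Question **B**.* Is there one such constant for all finite abelian groups?

*Question **C**.* Can we take $C=4$ in Question **A**?

The history is as follows.

Rankin determined in 1948 when two generators admit a tour [11]. Trotter and Erdős treated the product of two directed cycles in 1978. In particular, it has no tour when the two lengths are relatively prime [12]. In the same year, Holsztyński and Strube showed that every connected abelian Cayley digraph has a directed Hamiltonian path [6].

Curran and Witte proved in 1985 that every product of three or more directed cycles has a tour [4]. In 1986, Witte proved the same for all connected Cayley digraphs of groups of prime power order [13].

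In 1999, Locke and Witte found infinitely many connected circulant digraphs of outdegree three without tours, among them $\operatorname{Cay}(\mathbb Z_{12k},\{6k,6k+2,6k+3\})$ [7]. Question **C** comes from their work, and Question **A** is its qualitative form.

More recently, Park has studied arc-disjoint Hamiltonian paths with two generators [9] and Hamilton decompositions of directed tori with equal sides [10]. Bedert, Draganić, Müyesser and Pavez-Signé have shown that large connected undirected Cayley graphs of arbitrary groups are Hamiltonian when the degree is at least $|G|^{1-c}$, for an absolute constant $c>0$ [1]. So far as we know, no bound on the outdegree independent of $|G|$ was known to force a tour, even for cyclic groups.

We settle Questions **A** and **B**.

**Theorem 1.** *There is an absolute constant $C$ such that $\operatorname{Cay}(G,S)$ has a tour whenever $|S|\ge C$.*

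Theorem 1 follows from two sufficient conditions. We call $s_1,\ldots,s_k$ *$R$-independent* when $c_1s_1+\cdots+c_ks_k\ne0$ for all integers $c_i$ with $|c_i|\le R$ which are not all zero.

**Theorem 2.** *There is an absolute constant $R$ such that $\operatorname{Cay}(G,S)$ has a tour whenever $S$ contains four $R$-independent elements.*

**Theorem 3.** *For every $d\ge2$ there is an $m$ with the following property. Suppose that $S$ contains $a,a+b_1,\ldots,a+b_m$, where each $b_i$ has order $d$ and the sum $\langle a\rangle+\langle b_1\rangle+\cdots+\langle b_m\rangle$ is direct. Then $\operatorname{Cay}(G,S)$ has a tour.*

In neither theorem do the distinguished elements have to generate $G$. Our constants are effective but enormous, and we do not settle Question **C**. Theorem 2 does confirm it for almost all generating sets, as we explain in Section 8.

The plan comes from Beluhov's construction of leaper tours [2]. He covers the board by disjoint cycles with a periodic structure, finds a connecting system of disjoint rhombus switches, and flips enough of them to merge all of the cycles. The connections which rhombuses cannot make are made by long alternating cycles, called combs, kept apart from one another.

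A rhombus switch in a Cayley digraph requires a nontrivial relation $s_1+s_2=s_3+s_4$, and $S$ may have none. In Section 3 we replace it with a switch which uses only commutativity. In Section 4 we build a periodic structure full of these switches. That structure will not usually fit the group exactly, so we lay down pieces of it and join their loose ends in Sections 5 and 6. Section 7 proves Theorem 3 by means of combs and deduces Theorem 1.

We borrow three further ideas. The placement of the pieces is a marker argument of the kind used by Gao and Jackson [5]. Constructing a fractional flow and then rounding it is familiar from Marks and Unger [8]. The rerouting of parallel paths in Section 7 is related to the factor group arguments surveyed in [14].

## 2 Preliminaries

A *pseudotour* is a permutation $f$ of $G$ such that $f(v)-v\in S$ for all $v$. We identify it with the set of arcs $v\to f(v)$. Thus a tour is a pseudotour with one cycle.

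Fix $a\in S$ and a subgroup $H$ of $G$, and let $K=H+\langle a\rangle$. We call the cosets of $H$ *layers*.

**Lemma 1.** *Suppose that $K\ne G$. Then there is a cyclic sequence of layers $\Lambda_j$ and elements $s_j\in S\setminus K$ such that $\Lambda_{j+1}=\Lambda_j+s_j-a$, no layer occurs more than twice, and every coset of $K$ contains some $\Lambda_j$.*

*Proof.* Every connected abelian Cayley digraph has a directed Hamiltonian path [6]. Indeed, take by induction such a path in the subgroup generated by all but one of the generators, and run through translates of it in successive cosets, joining them by the remaining generator.

Apply this to the subgroup of $G/H$ generated by the elements $s-a$ with $s\in S\setminus K$. Then return to the start along a shortest directed path. The resulting closed walk visits each vertex at most twice, and our subgroup maps onto $G/K$. $\square$

We call this sequence the *itinerary*. Consecutive layers in it lie in different cosets of $K$. When $K=G$, the itinerary is empty.

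We write $e_1,e_2,e_3$ for the unit vectors of $\mathbb Z^3$ and $\|x\|$ for the maximum norm.

## 3 Switches

Let $f$ be a pseudotour. Consider a family of vertex-disjoint paths of $f$, each with at least one arc. Suppose that the same vertices can be covered by a second family of vertex-disjoint directed paths with the same initial vertices. Suppose, furthermore, that two initial vertices $u$ and $u'$ exchange their final vertices and all others keep theirs.

We call this a *switch*, and we say that it *links* $u$ and $u'$. To *flip* it is to replace the first family with the second. The result is again a pseudotour.

A system of switches is *disjoint* when no arc of $f$ belongs to two of them. It is *connecting* when the equivalence relation generated by "$u$ and $u'$ are linked or lie on the same cycle of $f$" has only one class.

The next lemma is our version of Lemma R of [2].

**Lemma 2.** *If some pseudotour has a disjoint connecting system of switches, then there is a tour.*

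*Proof.* Let $U$ be the set of vertices which are not interior to any path of any switch. By disjointness, $U$ contains the endpoints of all of these paths. So every cycle meets $U$, both before and after any flips.

For $u\in U$, let $\varphi(u)$ be the next vertex of $U$ along the current pseudotour. The cycles of $\varphi$ correspond to those of the pseudotour. Flipping a switch which links $u$ and $u'$ exchanges $\varphi(u)$ with $\varphi(u')$ and leaves the other switches intact. When $u$ and $u'$ lie on different cycles of $\varphi$, this merges the two cycles.

Perform such flips for as long as possible. At the end every linked pair lies on a common cycle. Since the system is connecting, only one cycle remains. $\square$

Our switches will all be copies of a single one. Consider the digraph on $\mathbb Z\times\mathbb Z^3$ with arcs from $(\tau,x)$ to $(\tau+1,x)$ and to $(\tau+1,x+e_i)$ for $i=1,2,3$. This is the Cayley digraph of the free abelian group on four generators. We call $\tau$ the *time* and $x$ the *position*.

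The following table lists positions at times $0,1,2,3$. We abbreviate $(1,0,0)$ to $100$, and so on.

| First family | Second family |
|---|---|
| $100\to100\to100\to110$ | $100\to110\to110\to110$ |
| $000\to001\to101\to101$ | $000\to100\to100\to101$ |
| $010\to110\to110\to111$ | $010\to011\to011\to011$ |
| $001\to011\to011\to011$ | $001\to001\to101\to111$ |

At each time, the two families occupy the same four positions. The first two paths keep their final vertices and the last two exchange theirs. We call this the *basic switch*. It links $010$ and $001$ at time $0$.

## 4 Fabrics

Fix an even integer $p\ge8$. A *line* is a two-way infinite path in $\mathbb Z^3$ with steps in $\{e_1,e_2,e_3\}$. A family of disjoint lines defines a permutation of $\mathbb Z^3$, which moves each point of a line to its successor and fixes all other points.

We use three kinds of families. Each consists of the lines listed below together with all of their translates by $p\mathbb Z^3$.

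(a) One coordinate axis.

(b) The straight line through the points $(j,1,0)$, and the zigzag
$$\cdots\to(0,j,j)\to(0,j,j+1)\to(0,j+1,j+1)\to\cdots.$$

(c) The zigzag
$$\cdots\to(1,j,j)\to(1,j+1,j)\to(1,j+1,j+1)\to\cdots.$$

The straight lines of (b) miss its zigzags, since $x_3-x_2$ is $-1$ modulo $p$ on the former and $0$ or $1$ on the latter.

A *row* is the permutation defined by any translate of one of these families. A *fabric* is a finite sequence of rows $\pi_0,\ldots,\pi_{T-1}$. It determines the arcs $(\tau,x)\to(\tau+1,\pi_\tau(x))$. These form disjoint paths from time $0$ to time $T$, which we call *strands*.

Consider row (b), followed by the row of kind (a) which contains the line through the points $(j,0,1)$, followed by row (c). The strands of this fabric which start at $100$, $000$, $010$ and $001$ are exactly the first family of the basic switch.

**Lemma 3.** *There is a fabric, together with a system of pairwise arc-disjoint translates of the basic switch in it, with the following property. For all $x\in\mathbb Z^3$ and all $i$, some switch links a vertex of the strand starting at $x$ to a vertex of the strand starting at $x+e_i$.*

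*Proof.* Rows commute with translations by $p\mathbb Z^3$, so there are only $3p^3$ pairs of strands to consider. We treat them one after another, appending new rows for each pair.

Let $y$ and $y'$ be the current positions of our two strands and let $\delta=y'-y$. Rows permute the residue classes modulo $p$, so $\delta\not\equiv0\pmod p$.

Suppose that some coordinate of $\delta$ other than the $j$-th is nonzero modulo $p$. Then the row of kind (a) in direction $e_j$ through either one of $y$ and $y'$ moves that point and fixes the other. By repeating this operation we can give $\delta_j$ any integer value.

If $\delta_2\equiv0\pmod p$, begin by making $\delta_2=-1$. Then, in all cases, make $\delta_3=1$, $\delta_2=-1$ and $\delta_1=0$, in this order. The two positions are now a translate of $010$ and $001$, and we append the corresponding translates of the three rows above.

Switches created at different stages use arcs at different times. Those created at the same stage are distinct translates by $p\mathbb Z^3$ and have no common vertices. $\square$

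## 5 Loose Ends

When we cut a finite piece out of a row, its lines acquire endpoints. We proceed to show that these can be joined up.

Let $H=\langle b_1,b_2,b_3\rangle$. For $v\in G$ and $x\in\mathbb Z^3$, we write $v+x$ for $v+x_1b_1+x_2b_2+x_3b_3$. The *distance* between two vertices $v$ and $v'$ of a layer is the least $\|x\|$ with $v'=v+x$.

A path in a layer is *monotone* when its steps lie in $\{b_1,b_2,b_3\}$. A *staircase* is a monotone path made of three straight legs, one in each direction, with the directions in the cyclic order $1,2,3$. The first leg may have any direction.

Fix a positive integer $w$. A *box* is a set $c+[-w,w]^3$, and its *interior* is $c+[-w+1,w-1]^3$. We measure coordinates near a box from its centre $c$. Some vertices of a box may be designated as *sources* or *sinks*. A source has one coordinate equal to $w$, a sink has one coordinate equal to $-w$, and in both cases the other two coordinates lie strictly between $-w$ and $w$.

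**Lemma 4.** *There is an absolute constant $\rho\ge3$ with the following property. Let $w\ge\rho$, and suppose that $x\mapsto v+x$ is injective for $\|x\|\le1000w$. Consider a family of boxes in one layer such that:*

*(i) their centres are at pairwise distances greater than $1000w$;*

*(ii) in each box the sources are at pairwise distances greater than $\rho$, and so are the sinks;*

*(iii) each box has equally many sources and sinks, except for at most two boxes with one source and no sinks and the same number of boxes with one sink and no sources.*

*Then the sources can be joined bijectively to the sinks by vertex-disjoint monotone paths which avoid the interiors of all boxes.*

*Proof.* By the integrality theorem for flows with vertex capacities, a fractional solution suffices. So we construct a flow along monotone paths which avoids all interiors. Every source will emit one unit, every sink will absorb one unit, and every vertex will carry at most one unit. All implied constants below are absolute.

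Let $L=20w$ and $M=3(3w/\rho)^2$. By (ii), a box has at most $M$ sources and at most $M$ sinks.

*Step 1. A coarse flow.* Extend the set of centres to a maximal subset $Z$ of the layer with pairwise distances greater than $L/2$. For each vertex $v$ of the layer, choose a nearest point $\nu(v)\in Z$. It is within distance $L/2$ of $v$, and
$$(L/2)^3\le|\nu^{-1}(z)|\le(L+1)^3\qquad\text{for all }z\in Z.$$

Draw a *coarse arc* from $z\in Z$ to $z'\in Z$ when $z'\in z+[2L,5L]^3$. Let $u=(3L,3L,3L)$. Then $\nu(v)\to\nu(v+u)$ and $\nu(v)\to\nu(v+u+e_i)$ are always coarse arcs. The images of $u$ and of the $u+e_i$ generate the finite group $H$, so the coarse digraph is strongly connected.

Let every vertex $v$ contribute weight $M/(L/2)^3$ to the arc $\nu(v)\to\nu(v+u)$. This gives a circulation which passes at least $M$ and at most $O(M)$ units through every point of $Z$. Next, pair off the exceptional boxes of (iii). For each pair, add one unit along a simple coarse path from the centre of the box with the source to the centre of the box with the sink.

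Now the outflow at $z$ minus the number of its sources equals the inflow at $z$ minus the number of its sinks. Denote the common value by $\theta_z$. Here a point which is not a centre has no sources or sinks. We have $0\le\theta_z=O(M)$.

*Step 2. Staircases.* Let $Q_z=z+[0,L]^3$, with one modification. If there is a centre within distance $10L$ of $z$, then it is unique, and we keep only those points all three of whose coordinates relative to that centre exceed $w$ in absolute value. In all cases $Q_z$ is a product of three sets of size at least $L/2$.

Distribute the outflow of $z$ as follows: $\theta_z$ units uniformly over $Q_z$, and one unit uniformly over $y+[1,\rho]^3$ for each source $y$ of $z$. Distribute the inflow in the same way over $Q_z$ and over the cubes $y-[1,\rho]^3$ at the sinks.

For each coarse arc $z\to z'$, choose a starting point and an ending point independently, in proportion to the outflow of $z$ and the inflow of $z'$. Send the weight of the arc along the resulting random staircase. When it starts beside a source, let its first leg be perpendicular to the face of that source. When it ends beside a sink, do the same with its last leg. By (i), these two cases never occur together. Otherwise, let the first leg have direction $1$. We call all of these staircases *long*.

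Long staircases avoid all boxes. Indeed, suppose that one meets the box with centre $c$. Then $z$ and $z'$ are both within distance $10L$ of $c$. If the staircase runs from $Q_z$ to $Q_{z'}$, then the two constant coordinates of each leg exceed $w$ in absolute value. If it starts beside a source, then $z=c$ and one coordinate exceeds $w$ throughout. Sinks are symmetric. Each case is a contradiction.

To complete the flow, send one unit from each source $y$ to a uniformly random point of $y+[1,\rho]^3$ along a *short* staircase whose first direction is uniformly random. Treat the sinks symmetrically. The flow is now conserved everywhere except at the sources and sinks.

*Step 3. Loads.* The cubes $y+[0,\rho]^3$ at the sources and $y-[0,\rho]^3$ at the sinks avoid all interiors and are pairwise disjoint. For two sources or two sinks of one box, this follows from (ii). For a source and a sink, it follows by comparing the coordinate in which the sink equals $-w$.

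The short staircase at $y$ visits a given vertex other than $y$ with probability at most $1/3$ if that vertex lies on an axis through $y$, and at most $1/\rho$ otherwise. So short staircases put a load of at most $1/3$ on every vertex which is not a source or a sink.

Now fix a vertex $v$. Only $O(1)$ coarse arcs can send a long staircase through $v$, since both of their ends must be within distance $10L$ of it. Fix one such arc $z\to z'$. A leg can contain $v$ only if its two constant coordinates agree with those of $v$.

For staircases from $Q_z$ to $Q_{z'}$, this has probability at most $(2/L)^2$ for each leg. So they contribute $O(M/L^2)=O(\rho^{-2})$.

Consider next the staircases which start beside the sources of one face. Their ending points are uniform in $Q_{z'}$. Project their starting points onto the plane of the face. By (ii), the total weight above any one point is at most $\rho^{-2}$, and all of the weight lies above a square of side $3w$. Hence the three legs contribute at most
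$$\rho^{-2},\qquad 3w\rho^{-2}\cdot\frac2L,\qquad(3w)^2\rho^{-2}\cdot\frac4{L^2},$$
respectively. Sinks are symmetric.

Therefore, sources and sinks carry one unit each, and all other vertices carry at most $1/3+O(\rho^{-2})$. This is less than one when $\rho$ is a sufficiently large integer. $\square$

## 6 Tours I

*Proof of Theorem 2.* Write the four independent elements as $a,a+b_1,a+b_2,a+b_3$. Let $H=\langle b_1,b_2,b_3\rangle$ and $K=H+\langle a\rangle$.

We choose the constants in the following order. Take $\rho$ from Lemma 4 and let $p=4\rho$. Take a fabric $\pi_0,\ldots,\pi_{T-1}$ from Lemma 3. Let
$$D=10^{15}(2T+1)\qquad\text{and}\qquad w=1000pD.$$
Finally, let $R$ be sufficiently large in terms of $w$.

By independence, the map $(\tau,x)\mapsto v+\tau a+x$ is injective for $|\tau|,\|x\|\le R/8$. It takes arcs of the digraph of Section 3 to arcs of $\operatorname{Cay}(G,S)$. So we may use these coordinates in all local arguments below, and we may assume that $|H|$ is as large as we wish in terms of $w$. Write
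$$E(t,r)=\{\tau a+x:\ |\tau|\le t,\ \|x\|\le r\}.$$

*Step 1. Gates.* For each step of the itinerary, we choose $u_j\in\Lambda_j$ and put $u'_j=u_j+s_j-a\in\Lambda_{j+1}$. We call these vertices *gates*. We require that no two gates differ by an element of $E(w,10^4w)$.

This can be arranged greedily. The gates $u_j$ and $u'_j$ do not conflict with each other, as they lie in different cosets of $K$. Each layer receives at most four gates. So the earlier gates exclude at most $8(2w+1)(2\cdot10^4w+1)^3$ choices of $u_j$, and this is less than $|H|$.

*Step 2. Anchors.* Let $Y$ be a maximal subset of $G$ no two of whose elements differ by an element of $E(D,w/10)$. We replace the points $y\in Y$ one by one with *anchors* $y+ja$, where $0\le j\le D$. We require that no anchor differs from another anchor, or from a gate, by an element of $E(T,2000w)$.

Only gates and points of $Y$ in $y+E(3D,2000w)$ can interfere with the choice at $y$. There is at most one such gate, and there are at most $6\cdot40000^3$ such points of $Y$. Each excludes at most $2T+1$ values of $j$, so a suitable value remains.

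Apply the maximality of $Y$ to $v+2Da$. We obtain that for every $v\in G$ there is an anchor
$$g=v+\sigma a+x\qquad\text{with}\qquad D\le\sigma\le4D,\quad\|x\|\le w/10.\tag{1}$$

*Step 3. The pseudotour.* For each anchor $g$ and each $0\le\tau<T$, draw the lines of $\pi_\tau$ near $g+\tau a$, with that vertex as the origin. Take a box with centre $g+\tau a+(c,0,0)$, where $0\le c<p$. When the row is of kind (b), choose $c$ to differ by $p/2$ modulo $p$ from the first coordinate of its zigzags. Otherwise let $c=0$.

Since lines are monotone, a line which meets the interior of this box does so in a single segment. Extend the segment by one step at each end, and call the result a *thread*. Declare its first vertex a sink and its last vertex a source.

Condition (ii) of Lemma 4 holds. Two straight lines of a row are at distance at least $p$, and two zigzags are at distance at least $(p-1)/2$. In kind (b), the endpoints of the straight threads are at distance at least $p/2$ from the zigzags, because $p$ divides $w$.

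In addition, make each gate $u_j$ the only sink of a box with centre $u_j+we_1$. Make each gate $u'_j$ the only source of a box with centre $u'_j-we_1$.

In every layer, condition (i) follows from Steps 1 and 2 together with injectivity, and condition (iii) follows from Lemma 1. So we may apply Lemma 4 to every layer.

The threads, the steps $u_j\to u'_j$ and the paths supplied by Lemma 4 fit together into vertex-disjoint cycles. Let $\pi$ be the permutation of $G$ which advances each vertex of these cycles by one step and fixes all other vertices. Then
$$f(v)=\pi(v)+a$$
is a pseudotour. It satisfies $f(u_j)=u_j+s_j$, and at all other vertices it uses one of our four distinguished generators. Furthermore, for every anchor $g$,
$$f(g+\tau a+x)=g+(\tau+1)a+\pi_\tau(x)\qquad\text{when }0\le\tau<T\text{ and }\|x\|\le w/2.$$

*Step 4. The switches.* At each anchor, take the switches of Lemma 3 which belong to pairs of strands starting in $[-w/4,w/4]^3$. All of their positions have norm at most $w/4+T+2<w/2$, so they are switches for $f$. Together they form a disjoint system.

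It remains to show that this system is connecting. Let $\sim$ be the equivalence relation of Section 3. By Lemma 3,
$$g+x\sim g\qquad\text{for every anchor }g\text{ and all }\|x\|\le w/4.\tag{2}$$

Call $v$ *regular* when none of $v,f(v),\ldots,f^{5D}(v)$ is one of the gates $u_j$. Up to and including the first visit to such a gate, we have $f^\sigma(v)\in v+\sigma a+[0,\sigma]^3$. We make three observations.

First, two regular vertices which differ by an element of $E(1,2)$ are equivalent. Indeed, take an anchor $g$ for one of them as in (1). Within $5D$ steps, both reach vertices $g+x$ with $\|x\|\le w/10+5D+2\le w/4$, and (2) applies.

Second, at least one of $v$ and $v+e_1$ is regular. Otherwise, the first gates $u_j$ which they reach differ by an element of $E(5D,5D+1)$, and so coincide. By injectivity, that gate is reached after the same number of steps from both vertices. This is impossible, since $f$ is a permutation.

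Third, each vertex $f(u_j)=u'_j+a$ is regular, by the separation of the gates.

Let $v^*=v$ when $v$ is regular and $v^*=v+e_1$ otherwise. The first two observations give $v^*\sim(v+a)^*$ and $v^*\sim(v+e_i)^*$. Hence all regular vertices in one coset of $K$ are equivalent.

Now let $v$ be arbitrary. If its cycle contains no $u_j$, then $v$ is regular. Otherwise, trace the cycle backwards to the nearest vertex $f(u_j)$. That vertex is regular and lies in the same coset of $K$ as $v$. Thus every coset of $K$ lies in a single equivalence class.

Finally, the arcs $u_j\to f(u_j)$ connect all cosets of $K$, by Lemma 1. So the system is connecting, and Lemma 2 gives a tour. $\square$

## 7 Tours II

When the differences between generators have small order, the lines of Section 4 close up by themselves. We can then rearrange a small bundle of strands in any way we like.

Let $F=\langle b_1\rangle\oplus\langle b_2\rangle$, where $b_1$ and $b_2$ have order $d\ge2$. A *shuffle* is a permutation of $F$ which moves each element by $0$, $b_1$ or $b_2$.

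**Lemma 5.** *There is an $\ell$, depending only on $d$, such that every permutation of $F$ is a product of exactly $\ell$ shuffles.*

*Proof.* The cyclic shift of one coset of $\langle b_1\rangle$ is a shuffle, and so is that of one coset of $\langle b_2\rangle$. Two such cosets meet in a single point $y$, and a commutator of the two shifts is a three-cycle on $\{y,y+b_1,y+b_2\}$. These triples form a connected hypergraph, so the three-cycles generate the alternating group.

The cycle of length $2d$ whose steps alternate between $b_1$ and $b_2$ is an odd shuffle. Thus the shuffles generate the symmetric group. Since that group is finite, no inverses are needed. We can pad shorter products with the identity. $\square$

*Proof of Theorem 3.* Let $H=\langle b_1,\ldots,b_m\rangle$ and $K=H+\langle a\rangle$. Take $\ell$ from Lemma 5, let $\Delta=5d(4\ell+1)$, and choose $r$ with $d^r\ge\Delta$. Put
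$$N=2(d+1)d^{r+3}\qquad\text{and}\qquad m=r+3+4(d+1)\Delta N.$$

Then $K=A\oplus F\oplus B$, where
$$A=\langle a,b_3,\ldots,b_{r+2}\rangle,\qquad F=\langle b_1,b_2\rangle,\qquad B=\langle b_{r+3},\ldots,b_m\rangle.$$
We call the listed generators of $B$ *spare*. There are more than $4(d+1)\Delta N$ of them.

*Step 1. The pseudotour.* The group $\mathbb Z_d^r$ has a tour with respect to its standard generators, namely the modular Gray code. Its $n$-th step increases coordinate $i$, where $i\le r$ is greatest such that $d^{i-1}$ divides $n$.

Take this tour on $\langle b_3,\ldots,b_{r+2}\rangle$, and let $q\ge2$ be the order of $a$. Replace each step $b_i$ with $q-1$ steps $a$ followed by one step $a+b_i$. We obtain a tour $\gamma$ of $A$ in which at least one of any two consecutive steps equals $a$.

Choose a representative $g$ of each coset of $K$, and define
$$f(g+t+y)=g+\gamma(t)+y\qquad(t\in A,\ y\in F\oplus B).$$
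This is a pseudotour. It commutes with translations by $B$, and $f(v)\in v+a+H$ for all $v$.

We call $t$ the *phase* of the vertex $g+t+y$, and we measure the distance between phases along the cycle $\gamma$. We call the cosets of $F$ *fibres* and the cosets of $A\oplus F$ *blocks*. Thus $f$ permutes the fibres of each block cyclically.

A *comb* is a cyclic sequence of distinct vertices $u_i$ such that each $u_i\to f(u_{i+1})$ is an arc. We call its vertices *marks*. To *flip* it is to replace the arcs $u_i\to f(u_i)$ with these new arcs. We will find vertex-disjoint combs such that:

(i) two marks in the same block have phases more than $2\ell$ apart;

(ii) every block contains a mark, and the new arcs connect all blocks.

*Step 2. A long comb.* If $K=G$, skip this step. Otherwise, start at a vertex of $\Lambda_0$ and follow the itinerary. On arriving in $\Lambda_j$ at a vertex $v_{j,0}$, put
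$$v_{j,k+1}=f^{-1}(v_{j,k}+a)\quad(0\le k<d),\qquad v_{j+1,0}=f^{-1}(v_{j,d}+s_j).$$
The terms $v_{j,0},\ldots,v_{j,d}$ all lie in $\Lambda_j$. We say that they form one *visit*.

One round of the itinerary defines a permutation of $\Lambda_0$ which commutes with translations by $B$. After at most $|H/B|=d^{r+2}$ rounds we return to the initial coset of $B$. After $d$ times as many we return to the initial vertex. Stop there, and number all visits cyclically. The resulting cyclic sequence has at most $N$ terms in each layer.

Its terms may repeat or lie too close together, so we displace them. Choose a spare generator $z_j$ for each visit, and let
$$u_{j,0}=v_{j,0}+z_j,\qquad u_{j,k}=v_{j,k}+kz_j+z_{j+1}\quad(1\le k\le d).$$
If $u'$ follows $u$ in this sequence, then $f(u')-u$ is one of $a+z_{j+1}$, $a+z_j$ and $s_j$. So it belongs to $S$.

We require that two terms lie in different blocks whenever their layers differ by $ia$ for some $|i|<\Delta$. Two such terms lie in the same coset of $K$, and so they do not belong to consecutive visits. Their displacements are therefore different linear forms in the variables $z_j$ over $\mathbb Z_d$. The requirement says that the difference of these two forms avoids one prescribed element of $B$.

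Choose the $z_j$ in order. Each requirement excludes at most one value of the last variable which occurs in it with a nonzero coefficient. Each variable occurs in at most $2(d+1)$ terms, and each term occurs in at most $2\Delta N$ requirements. So there are enough spare generators to satisfy them all.

The $u_{j,k}$ are now distinct, and they form a comb which meets every coset of $K$. Two of its marks in the same block have phases at least $\Delta$ apart. In particular, each block contains at most $|A|/\Delta$ of them.

*Step 3. Short combs.* The blocks within one coset of $K$ are indexed by $B$. Call a coset of $\langle z\rangle$ in $B$, with $z$ spare, a *ring*.

There is a connected family of rings which covers every element of $B$ once or twice, and at least two elements only once. This follows by induction on the number of spare generators. For one generator, take the only ring. For each further generator, take $d$ translates of the previous family and add the ring through the copies of one element which was covered only once.

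In each coset of $K$, treat the rings of this family one at a time. For a ring in direction $z$, choose a phase $t$ with $\gamma(t)=t+a$ which is more than $2\ell$ away from the phases of all existing marks in its $d$ blocks. This is possible because at least $|A|/2$ phases satisfy the first condition, while the second excludes at most
$$d\left(\frac{|A|}{\Delta}+1\right)(4\ell+1)\le\frac{2d(4\ell+1)}{\Delta}\,|A|<\frac{|A|}2.$$

Let $v$ be a vertex of phase $t$ in one of these blocks. Then $v,v+z,\ldots,v+(d-1)z$ is a comb, whose new arcs all use the generator $a+z$. Once all rings have been treated, conditions (i) and (ii) hold.

*Step 4. The tour.* Flip all of the combs. Cut the cyclic sequence of fibres in each block just after every fibre which contains a mark. Call the resulting pieces *stretches*.

By (i), every stretch has at least $2\ell$ steps, and at least $\ell$ of them equal $a$. At each of these we may insert an arbitrary shuffle, using the generators $a$, $a+b_1$ and $a+b_2$. By Lemma 5, we can therefore cover the stretch with $d^2$ disjoint paths which realise any prescribed bijection from its first fibre to its last.

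Contract each stretch to a single node, keeping the arcs which leave its last fibre. Every node has indegree and outdegree $d^2$. Consecutive stretches of a block are still joined by $d^2-1$ arcs of $f$, so by (ii) the contracted digraph is connected. Hence it has an Euler circuit.

At each node, that circuit matches the incoming arcs to the outgoing ones. Realise this bijection inside the corresponding stretch. The result is a tour of $\operatorname{Cay}(G,S)$. $\square$

It remains to show that one of our two sufficient conditions always applies.

*Proof of Theorem 1.* Take $R$ from Theorem 2. Let $m$ exceed by at least $R$ all of the numbers supplied by Theorem 3 for $2\le d\le R$. Suppose that $|S|$ is sufficiently large in terms of $R$ and $m$.

By Theorem 2, we may assume that a maximal $R$-independent sequence in $S$ has at most three terms. Then every $s\in S$ satisfies $js=h$, where $1\le j\le R$ and $h$ is a combination of these terms with coefficients in $[-R,R]$. There are at most $R(2R+1)^3$ such pairs $(j,h)$, so a large subset $S'$ of $S$ shares the same pair. Fix $s'\in S'$. Every element of $S'-s'$ is annihilated by $j$.

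Order $S'-s'$ arbitrarily. Colour each pair by the order of its difference. Colour each increasing $(m+1)$-tuple by the set of all linear relations over $\mathbb Z_j$ which it satisfies. By Ramsey's theorem, some increasing sequence $y_0,y_1,\ldots,y_{2m+1}$ is homogeneous for both colourings. Let $d$ be the common order of its differences, so that $2\le d\le R$.

Suppose that $\sum_{i=0}^m c_iy_{2i}=0$. The same relation holds with any one $y_{2i}$ replaced by $y_{2i+1}$. Thus $c_i(y_{2i+1}-y_{2i})=0$, and $d$ divides $c_i$ for every $i$. It follows that the elements $b_i=y_{2i}-y_0$ with $1\le i\le m$ form a basis of a subgroup isomorphic to $\mathbb Z_d^m$.

Let $a=s'+y_0$. Then $a$ and all of the $a+b_i$ belong to $S$. The intersection of $\langle a\rangle$ with our subgroup is cyclic, so it has at most $d$ elements. For each nonzero element of it, discard one $b_i$ which occurs in its expansion. The remaining $b_i$ satisfy the hypotheses of Theorem 3. $\square$

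## 8 Further Work

Question **C** remains open for outdegrees between four and the constant of Theorem 1. By Theorem 2, every four generators of a counterexample satisfy a nonzero relation with coefficients of absolute value at most $R$. Each such relation has at most $Rn^3$ solutions in $\mathbb Z_n^4$. So, for each $k\ge4$, only $O(n^{k-1})$ of the $n^k$ sequences of length $k$ in $\mathbb Z_n$ can give a connected circulant digraph without a tour.

The remaining cases include a fixed small set of integers as generators with $n$ tending to infinity. These digraphs are one-dimensional on a large scale, and they leave no room for the boxes of Section 5.

The number four in Theorem 2 cannot be lowered to two, as the product of two long directed cycles of relatively prime lengths shows. Can it be lowered to three? The family of Locke and Witte quoted in the introduction does not rule this out, since it has a generator of order two. The basic switch uses all four generators, so a different way of merging cycles would be needed.
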